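\documentclass[11pt,oneside]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\one}{\mathbf 1}
\newcommand{\ex}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\den}{den}

\begin{document}
\title[Ergodic averages along integers and primes near $L^1$]{Oscillation, jump and maximal inequalities near $L^1$ for polynomial ergodic averages along integers and primes}
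\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the oscillation and jump inequalities of Mehlhop and S{\l}omian hold with constant $O((p-1)^{-11})$ as $p\to1$, and with the supremum over the jump size inside the norm. For a single polynomial in one variable we prove the maximal inequality with the optimal constant $O((p-1)^{-1})$. Hence the pointwise ergodic theorems along the squares, along the primes, and along the values of any integer polynomial at integers or primes hold on $L\log L$.
\end{abstract}
\maketitle

\section{Introduction}
Mehlhop and S{\l}omian \cite{MS} proved uniform oscillation and jump inequalities on $L^p$, $1<p<\infty$, for polynomial ergodic averages and Cotlar type operators over multi-dimensional sets of primes. The dependence of their constants on $p$ is not specified, and on $L^1$ the averages can diverge. In this paper we strengthen their inequalities and carry them to Orlicz spaces of logarithmic type. In the one-variable case we reach $L\log L$, the exact class for integrability of the maximal function.

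\subsection{Statement of results}
Let $S_1,\dots,S_d$ be commuting invertible measure preserving transformations of a $\sigma$-finite space $(X,\mu)$, and write $S^m=S_1^{m_1}\cdots S_d^{m_d}$. Fix a polynomial mapping $\mathcal P\colon\Z^k\to\Z^d$ with integer coefficients and $\mathcal P(0)=0$. Fix also an open convex neighbourhood $\Omega$ of the origin in the unit ball of $\R^k$, and put $\Omega_t=t\Omega$. Given $k=k'+k''$, let
\[
\Lambda(n)=\prod_{k'<i\le k}\one_{\mathbb P}(|n_i|)\log|n_i|,\qquad \vartheta(t)=\sum_{n\in\Omega_t\cap\Z^k}\Lambda(n),
\]
where $\mathbb P$ is the set of primes. The operators studied in \cite{MS} are
\[
\mathcal A_tf(x)=\frac1{\vartheta(t)}\sum_{n\in\Omega_t\cap\Z^k}\Lambda(n)f(S^{\mathcal P(n)}x),\qquad
\mathcal H_tf(x)=\sum_{0\ne n\in\Omega_t\cap\Z^k}\Lambda(n)K(n)f(S^{\mathcal P(n)}x),
\]
with $\mathcal A_t=0$ if $\vartheta(t)=0$. The kernel satisfies $|K(x)|\lesssim|x|^{-k}$ and has integral zero over every $\Omega_{t'}\setminus\Omega_t$. In place of the Lipschitz condition of \cite{MS} we require only that, for some $a>0$,
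\[
|K(x+y)-K(x)|\lesssim|y|^a|x|^{-k-a}\qquad\text{when }2|y|\le|x|.
\]

For a path $(a_t)_{t>0}$, let $N_\lambda(a_t)$ be the supremum of those $n$ for which there are $t_0<\dots<t_n$ with all $|a_{t_i}-a_{t_{i-1}}|\ge\lambda$. For a finite increasing sequence $I$ in $(0,\infty)$, let
\[
O_I^2(a_t)=\Big(\sum_j\sup_{I_j\le t<I_{j+1}}|a_t-a_{I_j}|^2\Big)^{1/2}.
\]
In one case we use the absence of Landau--Siegel zeros, which is the main theorem of the recent preprint \cite{OAI}; see also \cite{Guo}.
\begin{itemize}
\item[(Z)] There is $c>0$ such that $(1-\beta)\log q\ge c$ for every real zero $\beta\in(0,1)$ of the $L$-function of a real primitive character of conductor $q\ge3$.
\end{itemize}

\begin{theorem}\label{T1}
Let $\mathcal M_t$ be $\mathcal A_t$ or $\mathcal H_t$. If $\mathcal M_t=\mathcal H_t$ and $k''\ge1$, assume \textup{(Z)}. Then for $1<p<\infty$, with $p_*=\max\{p,p/(p-1)\}$,
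\[
\Big\|\sup_{\lambda>0}\lambda N_\lambda(\mathcal M_tf)^{1/2}\Big\|_{L^p(X)}+\sup_I\|O_I^2(\mathcal M_tf)\|_{L^p(X)}\le Cp_*^{11}\|f\|_{L^p(X)}.
\]
The constant $C$ depends only on $k$, $\deg\mathcal P$, $\Omega$ and $K$.
\end{theorem}

For the maximal function in one variable we find the true exponent.

\begin{theorem}\label{T2}
Let $P\in\Z[n]$ be nonconstant and let $\mathbb A$ be $\mathbb N$ or $\mathbb P$. For an invertible measure preserving transformation $S$ put
\[
\mathcal B_Nf(x)=\frac1{|\mathbb A\cap[1,N]|}\sum_{n\in\mathbb A\cap[1,N]}f(S^{P(n)}x).
\]
Then for $1<p<\infty$,
\[
\Big\|\sup_{N\ge2}|\mathcal B_Nf|\Big\|_{L^p(X)}\le C_P\,\frac p{p-1}\,\|f\|_{L^p(X)}.
\]
For every $P$ and both choices of $\mathbb A$, the order $(p-1)^{-1}$ is optimal.
\end{theorem}

The proofs do not use the Ionescu--Wainger theorem \cite{IW}. We decompose $f$ by a Calder\'on--Zygmund stopping time that runs over boxes and arithmetic progressions together. Each piece is well spread over the residue classes of its progression, and its averages can be estimated in $\ell^2$. For Theorem~\ref{T2} the stopping rule also contains an entropy term. It makes the residues of a piece modulo primes of intermediate size nearly independent, though not nearly uniform.

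\begin{corollary}\label{C}
Suppose that $\mu(X)<\infty$.
\begin{itemize}
\item[(i)] If $f\in L\log L$, then $\sup_N|\mathcal B_Nf|\in L^1$, and $\mathcal B_Nf$ converges almost everywhere and in $L^1$.
\item[(ii)] Under the hypotheses of Theorem~\ref{T1}, let $f\in L(\log L)^{11}$. Then $\sup_\lambda\lambda N_\lambda(\mathcal M_tf)^{1/2}$ and $O^2_I(\mathcal M_tf)$ are bounded in $L^1$, uniformly in $I$, and $\mathcal M_tf$ converges almost everywhere and in $L^1$.
\end{itemize}
\end{corollary}

We add some comments.
\begin{enumerate}
\item The bounds in Corollary~\ref{C} follow from Yano's extrapolation theorem \cite{Y}. Convergence in (i) then follows from the known convergence on $L^2$ \cite{B,N}. In (ii) it follows because every $N_\lambda$ is finite.
\item In \cite{MS} the supremum over $\lambda$ stands outside the norm. Thus Theorem~\ref{T1} is stronger for each fixed $p$ as well.
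\item Theorem~\ref{T2}, and Theorem~\ref{T1} for $\mathcal A_t$, do not rely on (Z). For $\mathcal H_t$ along primes some such input is necessary; see Section~\ref{S:rem}.
\item We do not claim that the exponent $11$ is optimal.
\end{enumerate}

\subsection{Historical background}
Wiener \cite{Wr} proved Corollary~\ref{C}(i) for Birkhoff's averages. Bourgain \cite{B} obtained convergence along polynomials on $L^p$ for all $p>1$, Wierdl \cite{Wl} did so along the primes, and Nair \cite{N} treated polynomials in primes on $L^2$. These theorems fail on $L^1$. This is due to Buczolich and Mauldin \cite{BuM} for the squares, and to LaVictoire \cite{LaV} for higher powers and for the primes.

In the range $1<p<\infty$ and for $k''=0$, variational, jump and oscillation inequalities were proved in \cite{MST}, \cite{MSZ3} and \cite{MSS,Sl} respectively; see \cite{KMSZ} for a recent unified treatment. With prime variables, the variational inequality is due to Trojan \cite{Tr1} and the other two to Mehlhop and S{\l}omian \cite{MS}.

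The closest results near $L^1$ concern the primes with $P(n)=n$. Trojan \cite{Tr2} proved convergence on $L(\log L)^2\log\log L$. Lacey, Mousavi and Rahimi \cite{LMR} obtained a weak type bound on $L\log L\log\log L$ under the generalized Riemann hypothesis. We know of no earlier convergence theorem on any space $L(\log L)^C$ for the squares, or for another polynomial of degree at least two.

Several ideas come from elsewhere. Passing to a progression on which a set is spread is used for S\'ark\"ozy's problem \cite{BlM,GS}, and decompositions into spread pieces appear in \cite{GLMWZ}. Lemma~\ref{L:large} exploits orthogonality of denominators, as do \cite{IW,BlM}. Lemma~\ref{L:medium} is a relative of the pinning lemmas of \cite{Mo,RT} and of entropic independence \cite{AJ}. We separate real and arithmetic variables as in \cite{Ta1}, and our treatment of large scales follows \cite{B,MST}.

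\section{Notation and necessary tools}
\subsection{Basic notation}
The positive constants $C,c,\delta$, and those implied by $\lesssim$, may change from line to line. They depend only on the data allowed in Theorems~\ref{T1} and~\ref{T2}, and never on a Lebesgue exponent. When $p$ is not a Lebesgue exponent it is a prime.

We write $\ex(x)=e^{2\pi ix}$ and $\hat f(\xi)=\sum_xf(x)\ex(x\cdot\xi)$, and we identify multipliers with their operators. The number of prime factors of $q$ is $\omega(q)$, and $\den\alpha$ is the order of $\alpha\in(\mathbb Q/\Z)^D$. Vectors carry the maximum norm. The symbol $\E$ denotes an average or an expectation. Norms on $\Z^D$ refer to counting measure, and norms on finite groups to the uniform probability measure.

\subsection{Seminorms}
Let $V^2(a)=\sup_{t_0<\dots<t_n}(\sum_i|a_{t_i}-a_{t_{i-1}}|^2)^{1/2}$. Call a seminorm $\cN$ on paths \emph{admissible} if it depends on finitely many times, satisfies $\cN\le V^2$, and obeys
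\[
\|\cN(\E[F|\mathcal G_t])\|_2\le C_0\|F\|_2
\]
for every decreasing family of $\sigma$-algebras on a probability space. Here $C_0$ is a large absolute constant.

We write $a|_u^{u'}$ for the stopped path $t\mapsto a_{\min\{\max\{t,u\},u'\}}$. If $\cN$ is admissible, so is $a\mapsto\cN(a|_u^{u'})$. By Doob's inequality, $O^2_I$ and $\sup_{t,t'}|a_t-a_{t'}|$ are admissible when restricted to a finite set of times.

\begin{lemma}\label{L:mart}
On any finite set of times the seminorm
\[
\cN(a)=\sup_n\sup_{t_0<\dots<t_n}n^{-1/2}\sum_i|a_{t_i}-a_{t_{i-1}}|
\]
is admissible and dominates $\sup_\lambda\lambda N_\lambda(a)^{1/2}$.
\end{lemma}
\begin{proof}
Only the martingale bound needs proof; we use the discretization of \cite{Ka}. Reverse time, and let $(F_n)$ be a finite martingale with $F_0=0$, maximal function $F^*$ and square function $SF$. For $\lambda\in2^\Z$ let $\tau_0=0$, and let $\tau_i$ be the first $n>\tau_{i-1}$ with $|F_n-F_{\tau_{i-1}}|\ge\lambda$. Let $n_\lambda$ count the finite $\tau_i$ with $i\ge1$. Any partition has at most $n_\lambda$ increments of size at least $2\lambda$, so $\cN(F)^2\lesssim\sup_\lambda\lambda^2n_\lambda$.

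Put $H_n^\lambda=F_{n-1}-F_{\tau_i}$ if $\tau_i<n\le\tau_{i+1}$ and $i\ge1$, and $H^\lambda_n=0$ if $n\le\tau_1$. This sequence is predictable and $|H_n^\lambda|\le\lambda\one_{\lambda\le F^*}$. Expanding the squares of the increments between stopping times gives
\[
\lambda^2n_\lambda\le(F^*)^2+(SF)^2+2\Big|\sum_n\overline{H^\lambda_n}(F_n-F_{n-1})\Big|.
\]
By Davis's inequality in the Hilbert space $\ell^2(2^\Z)$, the supremum over $\lambda$ of the last term has expectation $\lesssim\E(F^*SF)\lesssim\|F\|_2^2$.
\end{proof}

\begin{lemma}\label{L:RM}
Let $J\ge2$, and let $(T_t)$ be a finite family of convolution operators whose kernels have total variation $O(J)$ in $\ell^1(\Z^D)$. Suppose that
\[
\Big\|\sum_{i=1}^n\pm(T_{t_i}-T_{t_{i-1}})\Big\|_{p\to p}\le B
\]
for all signs and all $t_0<\dots<t_n$ with $n\lesssim J^{3p_*}$. Then $\|V^2(T_tf)\|_p\lesssim(Bp_*\log J+J^{-1})\|f\|_p$.
\end{lemma}
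\begin{proof}
Cut the times into $n\lesssim J^{1+2p_*}$ consecutive blocks, in each of which the kernels vary by at most $J^{-2p_*}$. The variation inside the blocks contributes $O(n^{1/\min\{p,2\}}J^{-2p_*})=O(J^{-1})$. By the Rademacher--Menshov inequality \cite[Lemma 2.5]{MSZ2}, the variation along their first points is bounded by $O(\log 2n)$ square functions of disjoint increments. Each has norm $O(B)$ by Khintchine's inequality.
\end{proof}

\subsection{Reductions: transference, lifting and restricted estimates}
By Calder\'on's principle \cite{Ca} it suffices to treat shifts. For Theorem~\ref{T1}, the lifting procedure \cite[Section 2.3]{MS} replaces $\mathcal P$ by
\[
\cQ(n)=(n^\gamma:0<|\gamma|\le\deg\mathcal P)\in\Z^D.
\]
Neither step changes constants. For Theorem~\ref{T2} we may assume $P(0)=0$, and we take $k=D=1$, $\cQ=P$ and $\Omega=(-1,1)$. In both cases $A_t,H_t,M_t$ denote the resulting convolution operators, built from $f(x-\cQ(n))$. Their kernels have variation $O(1)$ in $\ell^1$ over each range $N\le t\le2N$, and are constant for $t\le1$.

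By Lemma~\ref{L:mart} and monotone convergence, Theorem~\ref{T1} is a consequence of the following.

\begin{theorem}\label{T3}
Under the hypotheses of Theorem~\ref{T1}, $\|\cN(M_tf)\|_p\lesssim p_*^{11}\|f\|_p$ for every admissible $\cN$.
\end{theorem}

We shall test our operators on sets.

\begin{lemma}\label{L:sets}
Let $T$ be sublinear, let $L\ge1$, and let $E,F$ range over nonempty finite subsets of $\Z^D$.
\begin{itemize}
\item[(a)] If $\|T\one_F\|_{\ell^1(E)}\le\min\{|E|,|F|\}\big(L+|\log(|E|/|F|)|\big)^4$, then $\|T\|_{p\to p}\lesssim p_*(L+p_*)^4$.
\item[(b)] If $\|T\one_F\|_{\ell^1(E)}\le\min\{|E|,|F|\}\big(1+\log^+(|E|/|F|)\big)$, then $\|T\|_{p\to p}\lesssim p/(p-1)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $f\ge0$ have finite support. Let $f^*$ be its decreasing rearrangement and $f^{**}(u)=u^{-1}\int_0^uf^*$. Write $f=\int_0^\infty\one_{f>\lambda}\,d\lambda$. In (a) this gives
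\[
(Tf)^*(u)\lesssim\sum_{l\in\Z}\min\{1,2^{-l}\}(L+|l|)^4f^*(2^{-l}u),
\]
and we take $L^p$ norms. In (b) it gives $\int_0^u(Tf)^*\le\int_0^uf^{**}$ for all $u$. Hence $\|Tf\|_p\le\|f^{**}\|_p$, and Hardy's inequality applies.
\end{proof}

\subsection{Boxes and Fourier multipliers}
Let $d_1,\dots,d_D$ be the degrees of the components of $\cQ$, and put $t\circ x=(t^{d_i}x_i)_i$. A \emph{box of generation $j$} is a translate of $\Z^D\cap\prod_i[0,2^{jd_i})$ by an element of $2^j\circ\Z^D$. Let $\varphi_j$ be the uniform probability on the box of generation $j$ containing $0$. For $|\theta|\le1/2$ we have $|\hat\varphi_j(\theta)-1|\lesssim|2^j\circ\theta|$ and $|\hat\varphi_j(\theta)|\lesssim|2^j\circ\theta|^{-1}$. Since $\hat\varphi_i(\theta)=\hat\varphi_u(\theta)\hat\varphi_{i-u}(2^u\circ\theta)$ for $i\ge u$,
\begin{equation}\label{phi}
\sup_{i\ge u}|\hat\varphi_i|+\sum_{i\ge u}|\hat\varphi_{i+1}-\hat\varphi_i|\lesssim|\hat\varphi_u|.
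\end{equation}

We use two standard facts.

\emph{The large sieve.} If the frequencies $\alpha$ are $2^{-j}$-separated, then $|\sum_\alpha c_\alpha\ex(\alpha\cdot y)|^2$ has mean $O(\sum|c_\alpha|^2)$ over any translate of a box of generation $j$.

\emph{The sampling principle} \cite[Corollary 2.1]{MSW}. Let $\mathfrak m$ be a multiplier on $\R^D$, supported in $|\theta|\le1/(2q)$, with values in a finite-dimensional normed space. For $1\le p\le\infty$, the $\ell^p$ norm of $\sum_{a\in\Z^D}\mathfrak m(\cdot-a/q)$ is at most $C_D$ times the $L^p$ norm of $\mathfrak m$.

\section{Preliminaries}
\subsection{Exponential sums}
We use Weyl's inequality in the following inverse form. It is the abelian case of \cite[Theorem 8.6 and erratum]{GT2}; a direct proof is in \cite{Ta2}.

\begin{itemize}
\item[(W)] Let $R=\sum R_\gamma n^\gamma$ be a real polynomial, let $0<\eta<1/2$, and let $N_i\ge\eta^{-C}$. Suppose that $|\sum_{n\in B}\ex(R(n))|\ge\eta\prod N_i$ for a product of intervals $B\subset\prod[-N_i,N_i]$. Then some positive integer $q\le\eta^{-C}$ satisfies $\|qR_\gamma\|_{\R/\Z}\le\eta^{-C}\prod N_i^{-\gamma_i}$ for all $\gamma\ne0$. Here $C$ depends only on the degree and the number of variables.
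\end{itemize}

Let $Q\ge3$. At most one real primitive character $\chi$ of conductor $q_\chi\le Q$ has a real zero $\beta>1-c/\log Q$; we call it \emph{exceptional}. Page's theorem \cite[Chapter 11]{MV} states that, for $q\le Q\le\exp(\sqrt{\log x})$ and $(b,q)=1$,
\begin{equation}\label{page}
\sum_{p\le x,\ p\equiv b\ (q)}\log p=\frac1{\phi(q)}\int_0^x\big(1-\one_{q_\chi\mid q}\chi(b)y^{\beta-1}\big)dy+O\big(xe^{-c\sqrt{\log x}}\big).
\end{equation}
Below, $\cI$ runs over the subsets of $\{k'+1,\dots,k\}$. If there is no exceptional character, the term with $\chi$ is absent and only $\cI=\emptyset$ occurs. Under (Z) we take $c$ so small that this always happens. Put
\[
G_\cI(\alpha)=\int_{\hat\Z^{k'}\times(\hat\Z^\times)^{k''}}\ex(\alpha\cdot\cQ(n))\prod_{i\in\cI}\chi(n_i)\,dn,\qquad G=G_\emptyset,
\]
where $dn$ is Haar probability measure.

\begin{lemma}\label{L:gauss}
The sum $G_\cI(\alpha)$ factors over primes, and its factor at $p^e\,\|\,\den\alpha$, $e\ge1$, is $O(\min\{p^{-1/2},p^{-\delta e}\})$. In particular $|G_\cI(\alpha)|\lesssim(\den\alpha)^{-\delta}$.
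\end{lemma}
\begin{proof}
Let $p$ be large. The numerator of the phase is nonconstant modulo $p$. If $e=1$, choose a variable that occurs in it. Its leading coefficient vanishes for a proportion $O(1/p)$ of the values of the other variables, and otherwise Weil's bound \cite[Chapter 11]{IK} gives $O(p^{-1/2})$. If $e\ge2$, averaging over $n+p^{e-1}\Z_p^k$ restricts the integral to the critical points modulo $p$, which have measure $O(1/p)$.

For every $p$, applying (W) on each class modulo $8p$ gives $O(p^{C-\delta e})$. The two bounds together prove the claim, with a smaller $\delta$.
\end{proof}

\subsection{Multipliers of the averaging operators}
Let $\mathfrak m_t$ be the multiplier of $M_t$, and let $\upsilon_\cI(y)=\prod_{i\in\cI}(-\chi(\operatorname{sgn}y_i)|y_i|^{\beta-1})$. For $t\ge1$ define $\Theta^\cI_t(\theta)$ to be
\[
\frac1{|\Omega_t|}\int_{\Omega_t}\ex(\theta\cdot\cQ(y))\upsilon_\cI(y)\,dy\qquad\text{or}\qquad\int_{\Omega_t\setminus\Omega_1}\ex(\theta\cdot\cQ(y))K(y)\upsilon_\cI(y)\,dy,
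\]
according as $M_t=A_t$ or $M_t=H_t$. Put $\Theta=\Theta^\emptyset$.

Let $\Delta$ denote an increment between times $t<t'$ in $[N,2N]$. Then $\Delta\Theta^\cI$ is the transform of a measure of total variation $O((t'-t)/N)$, supported where $|N^{-1}\circ x|\lesssim1$. This measure has integral zero if $\cI=\emptyset$. Van der Corput's lemma \cite[Proposition B.2]{MSZ2} gives
\begin{equation}\label{vdc}
|\Delta\Theta^\cI(\theta)|\lesssim|N\circ\theta|^{-\delta}.
\end{equation}
We call $\xi$ \emph{major at scale $N$} if $\xi=\alpha+\theta$ with $\den\alpha\le Q$ and $|N\circ\theta|\le Q$.

\begin{lemma}\label{L:circle}
Let $\log N\ge C\log^2Q$. Up to an error $O(Q^{-\delta}\log^CN)$, the increment $\Delta\mathfrak m(\xi)$ equals $\sum_\cI G_\cI(\alpha)\Delta\Theta^\cI(\theta)$ if $\xi=\alpha+\theta$ is major at scale $N$, and $0$ otherwise.
\end{lemma}
\begin{proof}
Cut $\Omega_{2N}$ into cubes of side $NQ^{-c}$. At an acceptable cost we discard the cubes near $\partial\Omega_t$, $\partial\Omega_{t'}$ or a coordinate hyperplane, and freeze $K$ on the others. As $c$ may be small, it suffices to prove the corresponding statement for
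\[
\mathcal S=N^{-k}\sum_{n\in B}\Lambda(n)\ex(\xi\cdot\cQ(n)),
\]
where $B$ is one cube. The case $\xi=0$ also permits replacing $\vartheta(t)\asymp t^k$ by $|\Omega_t|$.

For major $\xi$, split into classes modulo $\den\alpha$ and apply \eqref{page} and partial summation in one variable at a time. Note that $G_\cI(\alpha)=0$ if $\cI\neq\emptyset$ and $q_\chi\nmid\den\alpha$. The error is $O(Q^Ce^{-c\sqrt{\log N}})$.

Now suppose that $|\mathcal S|\ge Y^{-1}\log^CN$, where $Y=Q^\delta$. We claim that every coefficient $R_\gamma$ of $\xi\cdot\cQ$ satisfies $\|qR_\gamma\|\le Y^CN^{-|\gamma|}$ for some $q\le Y^C$. For small $\delta$ this makes $\xi$ major.

If $\gamma$ involves $n_1$ and another variable, write $n=(u,v)$ with $u=n_1$. Two applications of the Cauchy--Schwarz inequality remove the weights and produce the phase
\[
R(u,v)-R(u',v)-R(u,v')+R(u',v').
\]
It has $R_\gamma$ as a coefficient, so (W) applies. Thus the claim holds for all mixed monomials. The mixed part of the phase is therefore nearly constant on products of progressions of step at most $Y^C$ and length $NY^{-C}$. On these the sum factors. Detecting the progressions by additive characters, we are reduced to one variable.

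For an integer variable use (W). For a prime variable use Vaughan's identity \cite[Chapter 13]{IK} with both parameters $Y^C$. The type I sums are covered by (W). The type II sums have phase $R(uv)$ with $u,v\ge Y^C$. After a division into rectangles, the same two Cauchy--Schwarz steps and (W) apply to them.
\end{proof}

\subsection{Parameters and the model operators}\label{S:par}
Put
\[
\sigma=4\deg\cQ,\qquad \eps_0=\frac1{16(2\sigma+1)},\qquad\eps_1=\frac{\eps_0}{100},\qquad\eps=\frac{\eps_1}{300}.
\]
Let $r$ be a large integer, $Q=e^r$ and $2\le J\le Q^{1/4}$. Let $\ell\ge1$ and $z$ satisfy one of
\[
\text{(I)}\quad z\ge r^{1+\eps_1};\qquad\qquad\text{(II)}\quad z=r,\quad D=1,\quad \ell=\sigma,\quad J\le\exp(r^{1/8}).
\]
Let $m_0$ be divisible by all primes up to $z$, with $\log m_0\lesssim\ell z$. Call $p$ \emph{free} if $p\nmid m_0$, and for each free $p$ fix a power $m_p\in[p,p^\ell]$ of $p$.

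Until the end of Section~\ref{S:model}, the letters $q$ and $s$ denote squarefree products of free primes. Put $m_q=\prod_{p\mid q}m_p$, $Y_q=(\Z/m_q\Z)^D$ and $Y_0=(\Z/m_0\Z)^D$. Let $x_q\in Y_q$ be the class of $x\in\Z^D$.

We are given a function $w_0$ on $Y_0$ with $\|w_0\|_1\le1$, and probability densities $w_p$ on $Y_p$ whose nontrivial Fourier coefficients are $O(p^{-1/2})$. Let $\fG(\alpha)$ be the Fourier coefficients of the product measure $w_0\prod w_p$. We assume that
\begin{equation}\label{decay}
|\fG(\alpha)|\le Q^{-1}\qquad\text{if }\den\alpha>Q^C.
\end{equation}
Choose $C_1$ large, then $C_2$ large in terms of $C_1$; the integer $r$ is large in terms of both. Set
\[
Q_1=e^{C_1\ell z},\qquad j_0=\lceil C_2\ell^2z\rceil,\qquad W=w_0\sum_{q\le Q_1}\prod_{p\mid q}(w_p-1).
\]
The \emph{model operator} associated with a kernel $\kappa$ is
\[
\cT[\kappa]f=\big((\varphi_{j_0}*\kappa)\,W\big)*f.
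\]
All frequencies that occur below have denominator at most $m_0Q_1^{4\ell}\le2^{j_0/(10D)}$. At most one such $\alpha$ lies within $2^{-j_0/2}$ of a given $\xi$. Hence, for $\|\kappa\|_1\lesssim1$, the multiplier of $\cT[\kappa]$ at $\xi$ is
\begin{equation}\label{symbol}
\fG(\alpha)(\hat\varphi_{j_0}\hat\kappa)(\xi-\alpha)+O(2^{-j_0/4}),
\end{equation}
where the first term is present only if $\alpha$ exists and is a frequency of $W$. Every $\alpha$ with $\den\alpha\le Q$ and $\fG(\alpha)\ne0$ is a frequency of $W$.

The following is the main estimate of the paper.

\begin{proposition}\label{P}
Let $0\le f\le1$ have finite support, let $|E|\le Q^{1/2}\|f\|_1$, and let $i$ range over the integers in $[j_0,J]$.
\begin{itemize}
\item[(a)] Suppose that $\|\kappa_i\|_1\lesssim1$, that $\kappa_i$ is supported where $|2^{-i-3r}\circ x|\lesssim1$, and that $\sum_i|\hat\kappa_i|\lesssim r$. Then
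\[
\Big\|\sum_i\cT[\kappa_i*\varphi_i]f\Big\|_{\ell^1(E)}\lesssim r^3\|f\|_1.
\]
\item[(b)] We have
\[
\big\|\sup_i|\cT[\varphi_i]f|\big\|_{\ell^1(E)}\lesssim r\,(1+z^{-\eps_1/20}\log^2J)\|f\|_1.
\]
\end{itemize}
\end{proposition}

\section{Proof of Proposition~\ref{P}}\label{S:model}
Call a free prime \emph{medium} if it is at most $r^{1+\eps_1}$, and \emph{large} otherwise. Let $\fP$ be the set of medium primes. In case (I) it is empty, and averages over it are read as $0$.

\subsection{The stopping time}
For nonzero $g\ge0$ on $\Z^D$, let $\pi^g_q$ be the density on $Y_q$ of the law of $x_q$, when $x$ has law $g/\|g\|_1$. Put
\[
\mathcal E(g)=r^{3/4}\,\E_{p\in\fP}\,\E_{Y_p}\big(\pi_p^g\log\pi^g_p\big)\in[0,r].
\]
A \emph{cell} $(I,s,a)$ consists of a box $I$ of generation in $[j_0,J]$, a number $s\le Q_1^4$ and a class $a$ modulo $m_0m_s$. If $0\le g\le1$ is nonzero and supported on $\{x\in I:x\equiv a\}$, its \emph{score} in this cell is
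\[
\log\frac{|Y_0||Y_s|\,\|g\|_1}{|I|}-\eps\log s+\mathcal E(g).
\]
The first term is at most $1$, so scores never exceed $r+1$.

We construct a finite tree. Each node has a fixed score and a current function. At the start there is only the root, with current function $f$ and score $-Br$, where $B$ is large in terms of the constant in \eqref{decay}.

For $i=J,J-1,\dots,j_0$ in turn, repeat the following for as long as possible. Find a node, a cell of generation $i$, and a function $g$ below the current function of the node, whose score in that cell exceeds the score of the node by at least $1$. For this node choose the cell of generation $i$ and the function $g$ with maximal score. Subtract $g$ from the current function of the node, and create a child with this score and with current function $g$.

The depth of the tree is $O(r)$, and the masses of the children are bounded below, so the process ends. We call the nodes other than the root \emph{atoms}. Let $g_\fa$ be the function with which the atom $\fa$ was created. Let $f^i$ and $g^i_\fa$ be the current functions of the root and of $\fa$ after step $i$, with $g_\fa^i=0$ if $\fa$ does not yet exist. At each depth the $g_\fa$ sum to at most $f$. Thus
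\begin{equation}\label{dec}
f=f^i+\sum_\fa g_\fa^i\quad\text{for each }i,\qquad\qquad\sum_\fa\|g_\fa\|_1\lesssim r\|f\|_1.
\end{equation}
We insert the $i$-th decomposition into the $i$-th operator.

The root is harmless. Testing cells with $s=1$ shows that $\varphi_i*f^i\lesssim Q^{-B}$. The part of $W$ with denominators at most $Q^C$ is bounded by $Q^{C(D+1)}$, so it contributes $O(Q^{-1})$ pointwise. By \eqref{decay} and \eqref{symbol}, the rest contributes $O(Q^{-1}\|f\|_2)$ in $\ell^2$. The sum over $i$ of these terms is $O(\|f\|_1)$ in $\ell^1(E)$.

From now on fix an atom, created at step $j$ with function $g_*$ in the cell $(I_*,s,a)$. Write $g^i$ for its current functions. They increase with $i\le j$, and $g^j=g_*$ by maximality. Put $v=\|g_*\|_1/|I_*|$ and $\pi_p=\pi_p^{g_*}$. Since the score is at least $-Br$,
\begin{equation}\label{size}
\log s\lesssim r,\qquad v\,|Y_0||Y_s|\ge Q^{-B-1}.
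\end{equation}
A \emph{piece} is a function $0\le g\le g^i\one_I$, where $I\subset I_*$ is a box of generation $i$. Its relative density is $\lambda=\|g\|_1/(v|I|)$. Writing $\mathrm{KL}$ for relative entropy, put
\[
\mathcal D(g)=r^{3/4}\,\E_{p\in\fP}\,\mathrm{KL}(\pi_p^g\,\|\,\pi_p)\ge0.
\]

\begin{lemma}\label{L:spread}
Let $g$ be a nonzero piece, let $q\le Q_1^3$ be coprime to $s$, and let $\pi_q^g(b)>0$. Then
\[
\log\big(\lambda\pi_q^g(b)\big)+\mathcal D(g\one_{x_q=b})\le2+\eps\log q.
\]
In particular $\lambda\pi^g_q\le e^2q^\eps$, and $\pi_p\le e^2p^\eps$ for medium $p\nmid s$.
\end{lemma}
\begin{proof}
Let $\Xi(x)=r^{3/4}\E_{p\in\fP}\log\pi_p(x_p)$. If $g_*(x)>0$, the score of $g_*-t\|g_*\|_1\one_{\{x\}}$ has derivative $-1+\mathcal E(g_*)-\Xi(x)$ at $t=0$. Maximality therefore gives $\Xi\ge\mathcal E(g_*)-1$ on the support of $g_*$. For $g'=g\one_{x_q=b}$ it follows that
\[
\mathcal E(g')=\mathcal D(g')+\frac1{\|g'\|_1}\sum_xg'(x)\Xi(x)\ge\mathcal D(g')+\mathcal E(g_*)-1.
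\]
On the other hand, $g'$ was not removed at step $i$. So its score in the cell $(I,sq,(a,b))$ exceeds that of the atom by less than $1$. The difference of these scores is $\log(\lambda\pi_q^g(b))-\eps\log q+\mathcal E(g')-\mathcal E(g_*)$.
\end{proof}

\subsection{The energy of a piece}
Let $\fP'$ consist of the medium primes not dividing $s$. Write $q=q_1q_2$ for the factorization into medium and large primes. Let
\[
\mathcal F=\{q:(q,s)=1,\ \omega(q_1)\le n_1,\ q_2\le Q_1\},\qquad n_1=\lfloor\log Q_1/\log r\rfloor.
\]
This set contains every $q\le Q_1$ coprime to $s$, and its elements are at most $Q_1^3$. Put $\tilde\pi_p=(1-1/r)\pi_p+1/r$ for $p\in\fP'$, and $\tilde\pi_p=1$ for large $p$. Let $\tilde\pi_q=\prod_{p\mid q}\tilde\pi_p$. For $q\in\mathcal F$ and a piece $g$, define functions on $Y_q$ by
\[
\Delta_{q,x}(b)=\prod_{p\mid q}\big(|Y_p|\one_{b_p=x_p}-\tilde\pi_p(b_p)\big),\qquad g^{[q]}=\frac1{v|I|}\sum_xg(x)\Delta_{q,x}.
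\]
We have $\|\Delta_{q,x}\|_1\le2^{\omega(q)}$. Expanding the product and using Lemma~\ref{L:spread}, we get
\begin{equation}\label{sup}
\|g^{[q]}\|_\infty\le e^2\prod_{p\mid q}(1+e^2)p^\eps\le e^2q^{2\eps}.
\end{equation}
Put $\psi_q(x)=\E_{Y_q}(\Delta_{q,x}\operatorname{sgn}g^{[q]})$. Then
\begin{equation}\label{dual}
\|g^{[q]}\|_1=\frac1{v|I|}\sum_xg(x)\psi_q(x).
\end{equation}
The function $\psi_q$ depends only on $x_q$ and is bounded by $2^{\omega(q)}$. For each $p\mid q$ it has mean zero in $x_p$ with respect to $\tilde\pi_p$.

\begin{lemma}[Large primes]\label{L:large}
Let $r^{1+\eps_1}/2\le U\le Q_1$, and let $m=\lceil Cr/\log U\rceil$ for a constant $C$ fixed before $C_2$. Then every piece satisfies
\[
\sum_{q_2\in\mathcal F\cap[U,2U)}\|g^{[q_2]}\|_1\lesssim U^{1-\eps_1/4}\,Q^{(B+1)/(2m)}\lambda^{1-1/(2m)}.
\]
\end{lemma}
\begin{proof}
Let $\psi$ be the sum of the $\psi_{q_2}$, and let $Z=\{x\in I:x\equiv a\}$. Expand $\E_Z\psi^{2m}$. Each term has a period that is coprime to $m_0m_s$ and at most $(2U)^{2m\ell}$. By the choice of $j_0$, we may replace the averages by complete ones with a total error $O(1)$. A complete average vanishes if some prime divides exactly one of the $2m$ indices.

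Put $\rho=1-\eps_1/4$. Since $m\le r$, we have $4mp^{-\rho}\le1$ for large primes $p$. Hence
\[
\E_Z\psi^{2m}\lesssim1+(2U)^{2m\rho}\prod_{p>r^{1+\eps_1}}\sum_{h\ne1}\binom{2m}h(2p^{-\rho})^h
\le1+(2U)^{2m\rho}\exp\Big(16m^2\sum_{p>r^{1+\eps_1}}p^{-2\rho}\Big).
\]
The last sum is $O(1/r)$, so $(\E_Z\psi^{2m})^{1/(2m)}\lesssim U^\rho$. Apply H\"older's inequality in \eqref{dual}, using $0\le g\le\one_Z$. By \eqref{size}, $|Z|\le2Q^{B+1}v|I|$, and the lemma follows.
\end{proof}

\begin{lemma}[Medium primes]\label{L:medium}
In case \textup{(II)}, let $n=\lfloor r^{1/8}\rfloor$ and $1\le l\le n_1$. Then every piece satisfies
\[
\E_{\omega(q_1)=l}\|g^{[q_1]}\|_1\lesssim2^l(l/n)^{\eps_0l/2}\big(\lambda+\exp(n-r^{1/4})\big),
\]
where $q_1$ runs over the products of $l$ distinct primes from $\fP'$.
\end{lemma}
\begin{proof}
The trivial bound $2^l\lambda$ suffices unless $l\le n$ and $\lambda\ge\exp(-r^{1/4})$, which we now assume. Let $x$ have law $g/\|g\|_1$. Independently, sample $p_1,\dots,p_n$ from $\fP'$ without replacement. Since $\log(m_0s)\lesssim r$, each choice is uniform on at least half of $\fP$. Put
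\[
h_i=p_1\cdots p_i,\qquad Z_i=\pi^g_{h_i}(x)/\tilde\pi_{h_i}(x).
\]
We claim that $\E Z_n^{\eps_0}\le2$.

Condition on $p_1,\dots,p_i$ and on $x_{h_i}=b$, and let $g'=g\one_{x_{h_i}=b}$. With $p=p_{i+1}$ we have
\[
Z_{i+1}/Z_i=\pi_p^{g'}(x)/\tilde\pi_p(x)\le r^{2\sigma+1}.
\]
Since $t^{\eps_0}-1\le t^{\eps_0}(1-1/t)$ for $t\ge1$, the conditional mean of $(Z_{i+1}/Z_i)^{\eps_0}$ is at most
\[
1+r^{1/16}\,\E_p\|\pi_p^{g'}-\tilde\pi_p\|_1.
\]
Suppose that $Z_i^{\eps_0}\ge1/r$. Then $\pi^g_{h_i}(b)\ge r^{-n-1/\eps_0}$, and Lemma~\ref{L:spread} gives $\mathcal D(g')\lesssim r^{1/4}$. By Pinsker's inequality, $\E_p\|\pi_p^{g'}-\tilde\pi_p\|_1\lesssim r^{-1/4}$. If instead $Z_i^{\eps_0}<1/r$, then $Z_{i+1}^{\eps_0}\le r^{-15/16}$. Altogether
\[
\E Z_{i+1}^{\eps_0}\le(1+Cr^{-3/16})\,\E Z_i^{\eps_0}+r^{-15/16},
\]
which proves the claim.

For fixed $h_n$, let $V$ be the average of the $\psi_{q_1}$ over $q_1\mid h_n$ with $\omega(q_1)=l$. These functions are orthogonal under $\tilde\pi_{h_n}$. So $|V|\le2^l$, and $V^2$ has mean at most $4^l\binom nl^{-1}$ under $\tilde\pi_{h_n}$. H\"older's inequality for this measure gives
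\[
\E_xV(x)\le(\E_xZ_n^{\eps_0})^{1/(1+\eps_0)}\,2^l\binom nl^{-\eps_0/(1+\eps_0)}.
\]
Average over $h_n$, and use \eqref{dual} and $\binom nl\ge(n/l)^l$.
\end{proof}

\begin{lemma}\label{L:energy}
Every piece satisfies
\[
\sum_{1<q\in\mathcal F}q^{-1+5\eps}\|g^{[q]}\|_2^2\lesssim z^{-\eps_1/10}(\lambda+J^{-1}).
\]
\end{lemma}
\begin{proof}
For $0\le l\le n_1$ and $U\in\{1,2,4,\dots\}$ put
\[
a(l,U)=\frac1{U(\lambda+J^{-1})}\sum_{q_2\in\mathcal F\cap[U,2U)}\E_{\omega(q_1)=l}\|g^{[q_1q_2]}\|_1.
\]
In case (I) only $l=0$ occurs. By \eqref{sup} and the bound $|\fP|r^{-1+7\eps}\le r^{2\eps_1}$, it suffices to show that
\begin{equation}\label{goal}
\sum_{(l,U)\ne(0,1)}\frac{r^{2\eps_1l}}{l!}\,U^{7\eps}a(l,U)\lesssim z^{-\eps_1/10}.
\end{equation}
For coprime $q,q'$ we have
\begin{equation}\label{slice}
\|g^{[qq']}\|_1\le2^{\omega(q')}\sum_{b\in Y_{q'}}\|(g\one_{x_{q'}=b})^{[q]}\|_1.
\end{equation}
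The functions on the right come from pieces whose relative densities $\lambda_b$ sum to $\lambda$.

First take $q'=q_1$ and apply Lemma~\ref{L:large}. We have
\[
\sum_b\lambda_b^{1-1/(2m)}\le(|Y_{q_1}|J)^{1/(2m)}(\lambda+J^{-1}),\qquad |Y_{q_1}|JQ^{B+1}\le e^{O(r)}.
\]
If the constant in the definition of $m$ is large, we obtain
\begin{equation}\label{a1}
a(l,U)\lesssim2^lU^{-\eps_1/8}.
\end{equation}
This is trivially true for $U=1$ as well.

Next let $l\ge1$ and $U\le\exp(r^{1/8})$. Take $q'=q_2$ in \eqref{slice} and apply Lemma~\ref{L:medium}. Since $|Y_{q_2}|\exp(n-r^{1/4})\le J^{-1}$,
\begin{equation}\label{a2}
a(l,U)\lesssim2^l(l/n)^{\eps_0l/2}\log2U.
\end{equation}

In \eqref{goal}, the nonzero terms with $l=0$ have $U>z/2$. By \eqref{a1} they sum to $O(z^{-\eps_1/10})$. By \eqref{a1} again, the terms with $l\ge1$ and $U>\exp(r^{1/8})$ sum to $O(\exp(2r^{2\eps_1}-\eps_1r^{1/8}/10))$. For the remaining terms, the geometric mean of \eqref{a1} and \eqref{a2} gives $a(l,U)\lesssim2^l(l/n)^{\eps_0l/4}U^{-\eps_1/20}$. Their sum is $O(r^{2\eps_1}n^{-\eps_0/4})=O(r^{-\eps_1})$.
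\end{proof}

\subsection{From energy to $\ell^1$ bounds}
Let $\fH$ be the Hilbert space of families $\phi=(\phi_q)_{q\in\mathcal F}$, where $\phi_q$ is a function on $Y_q$ with mean zero in each coordinate, and
\[
\|\phi\|^2=\sum_qq^{-1+5\eps}\|\phi_q\|_2^2.
\]
Put $\Delta_x=(\Delta_{q,x})_q\in\fH$ and $\cL g(x)=g(x)\Delta_x$. Let $\cL^\circ g$ be $\cL g$ without its component $q=1$.

Suppose that $0\le g\le g^i$. A translate of a box of generation $i$ meets at most $2^D$ such boxes, and $g$ restricts to a piece on each intersection. Applying Lemmas~\ref{L:spread} and~\ref{L:energy} and summing over translates, we get
\begin{equation}\label{en}
\varphi_i*g\lesssim v,\qquad\|\varphi_i*\cL^\circ g\|^2_{\ell^2(\fH)}\lesssim z^{-\eps_1/10}\,v\,\big(\|g\|_1+J^{-1}\|g_*\|_1\big).
\end{equation}

Let $T_p$ be convolution with $w_p$, let $T_q=\bigotimes_{p\mid q}T_p$, and put $u_p=T_p\tilde\pi_p-1$. Define
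\[
H_\zeta[\phi]=\sum_{q\in\mathcal F}\zeta^{\omega(q_1)}\,T_q\phi_q\prod_{p\in\fP',\ p\nmid q}(1+\zeta u_p).
\]
Let $h[\phi]$ be the sum of the coefficients of $\zeta^0,\dots,\zeta^{n_1}$ in this polynomial. Put
\[
w=w_0\prod_{p\mid s}w_p,\qquad W_*=w\sum_{q\in\mathcal F}\prod_{p\mid q}(w_p-1).
\]
Since $w_p(y-x)-1=u_p(y)+T_p\Delta_{p,x}(y)$, we have $W_*(y-x)=w(y-a)h[\Delta_x](y)$ for $x\equiv a$. Consequently, for $0\le g\le g_*$,
\begin{equation}\label{rep}
\big((\varphi_{j_0}*\kappa)W_*\big)*g=\cR(\kappa*\cL g),\qquad\text{where}\quad\cR\Phi(y)=w(y-a)\sum_x\varphi_{j_0}(y-x)\,h[\Phi(x)](y).
\end{equation}
The $L^2$ norm of $h[\phi]$ can be large. We show that $h[\phi]$ nevertheless factors into functions with bounded $L^2$ norms and small denominators.

\begin{lemma}\label{L:R}
For any finite family of $\fH$-valued functions $\Phi_\nu$,
\[
\Big\|\Big(\sum_\nu|\cR\Phi_\nu|^2\Big)^{1/2}\Big\|_1\lesssim\sum_x\Big(\sum_\nu\|\Phi_\nu(x)\|^2\Big)^{1/2}.
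\]
\end{lemma}
\begin{proof}
Let $R=r^{2\eps}$ and $p\in\fP'$. By Lemma~\ref{L:spread} and the hypothesis on $w_p$,
\[
0\le1+u_p\le R,\qquad\|u_p\|_2^2\le R/p.
\]
Put $\varpi_p=\max\{1+u_p,1/R\}$. It differs from $1+u_p$ on a set of measure at most $4R/p$, so $1\le\E\varpi_p\le1+4/p$. For a scalar $c$ and a function $\psi$ of mean zero on $Y_p$,
\begin{equation}\label{q1}
\E\frac{|c(1+u_p)+\psi|^2}{\varpi_p}\le|c|^2+2|c|\|\psi\|_2\Big(\frac{4R}p\Big)^{1/2}+R\|\psi\|_2^2\le\Big(1+\frac4p\Big)|c|^2+2R\|\psi\|_2^2.
\end{equation}
For real $|t|\le2$, Taylor's formula gives $|\varpi_p^t-1|\lesssim R^3|u_p|$ and $\E\varpi_p^t=1+O(R^5/p)$. Expanding the square as before, we find for $|\zeta|\le2$ that
\begin{equation}\label{q2}
\E\frac{|c(1+\zeta u_p)+\zeta\psi|^2}{\varpi_p^{\operatorname{Re}\zeta}}\le\Big(1+\frac{CR^5}p\Big)|c|^2+CR^2\|\psi\|_2^2.
\end{equation}

On functions of mean zero, $T_p$ has squared norm $O(1/p)$. Moreover $CR^2\le p^{5\eps}$. Put
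\[
V_\zeta=\prod_{p\in\fP'}\varpi_p^{\zeta/2},\qquad V'_\zeta[\phi]=H_\zeta[\phi]/V_\zeta.
\]
We take tensor products of \eqref{q1} and of \eqref{q2}, and use $\sum_{p\in\fP}1/p\lesssim1$. It follows that $\|V_\zeta\|_2$ and $\|V'_\zeta\|_{\fH\to L^2}$ are $O(1)$ at $\zeta=1$, and at most $e^{CR^5}$ for $|\zeta|\le2$. By Cauchy's estimate, the Taylor coefficients $V^{(i)}$ and $V'^{(i)}$ have norms at most $2^{-i}e^{CR^5}$. For $i\le n_1$ they are sums of functions on the groups $Y_q$, $q\in\mathcal F$. Now
\[
h[\phi]=\Big(\sum_{i\le n_1/2}V^{(i)}\Big)\Big(\sum_{i\le n_1/2}V'^{(i)}[\phi]\Big)+\sum_{\substack{i+i'\le n_1\\ \max\{i,i'\}>n_1/2}}V^{(i)}V'^{(i')}[\phi].
\]
Since $n_1\ge r/\log r$ and $R^5=r^{10\eps}$, this expresses $h[\phi]$ as a sum of products $V\,V'[\phi]$ with $\sum\|V\|_2\|V'\|_{\fH\to L^2}\lesssim1$.

Fix one such product. The functions $|w(\cdot-a)|^{1/2}V$ and $|w(\cdot-a)|^{1/2}V'[\phi]$ have $2^{-j_0}$-separated frequencies. The function $w$ depends on other coordinates than $V$ and $V'[\phi]$, and $\|w\|_1\le1$. So the Cauchy--Schwarz inequality and the large sieve give, for every $x$,
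\[
\sum_y\varphi_{j_0}(y-x)|w(y-a)V(y)|\Big(\sum_\nu|V'[\phi_\nu](y)|^2\Big)^{1/2}\lesssim\|V\|_2\|V'\|\Big(\sum_\nu\|\phi_\nu\|^2\Big)^{1/2}.
\]
Take $\phi_\nu=\Phi_\nu(x)$, and sum over the products and over $x$.
\end{proof}

\subsection{Summing over scales}
We may replace $W$ by $W_*$. Indeed, the Fourier coefficients of $W_*-W$ are at most $Q_1^{-1/3}$. As in \eqref{symbol}, the error at scale $i$ has $\ell^2$ norm $O(Q_1^{-1/3}|I_*|^{1/2})$. It is supported on at most $Q^C|I_*|$ points. By \eqref{size} and the choice of $C_1$, the errors sum to $O(\|g_*\|_1)$ in $\ell^1$. So we can use \eqref{rep}.

If the $\Phi_\nu$ are supported on a common set of $O(|I_*|)$ points, Lemma~\ref{L:R} gives
\begin{equation}\label{CS}
\Big\|\Big(\sum_\nu|\cR\Phi_\nu|^2\Big)^{1/2}\Big\|_1\lesssim\Big(|I_*|\sum_\nu\|\Phi_\nu\|_{\ell^2(\fH)}^2\Big)^{1/2}.
\end{equation}
For an integer interval $U\subset[j_0,j]$ put $d_U=g^{\max U}-g^{\min U-1}$, where $g^{j_0-1}=0$. Consider the dyadic grid of intervals based at $j_0$. Each $[j_0,i]$ is partitioned by a family $\mathcal U(i)$ of grid intervals of distinct lengths, and $g^i=\sum_{U\in\mathcal U(i)}d_U$. By \eqref{en}, summing over the grid intervals of one fixed length,
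\begin{equation}\label{en2}
|I_*|\sum_U\|\varphi_{\max U}*\cL^\circ d_U\|_2^2\lesssim z^{-\eps_1/10}\|g_*\|_1^2,\qquad
|I_*|\sum_U\|\varphi_{\max U}*\cL d_U\|_2^2\lesssim\|g_*\|_1^2.
\end{equation}

\emph{Part} (a). We estimate $\cR\sum_{i\le j}\kappa_i*\varphi_i*\cL g^i$. By \eqref{en}, $\|\varphi_i*\cL g^i\|_{\ell^1(\fH)}\lesssim\|g_*\|_1$. By Lemma~\ref{L:R}, the terms with $i>j-3r$ therefore cost $O(r\|g_*\|_1)$.

The other terms are supported on a common set of $O(|I_*|)$ points. Their sum splits, according to the length of $U$, into $O(\log J)$ functions
\[
\Phi=\sum_U\ \sum_{i\le j-3r:\ U\in\mathcal U(i)}\kappa_i*\varphi_i*\cL d_U.
\]
Each $i$ occurs at most once in $\Phi$. By \eqref{phi} and the hypothesis on $\hat\kappa_i$,
\[
\|\hat\Phi(\xi)\|\lesssim r\max_U\|(\varphi_{\max U}*\cL d_U)^\wedge(\xi)\|.
\]
Plancherel's theorem, \eqref{CS} and \eqref{en2} give $\|\cR\Phi\|_1\lesssim r\|g_*\|_1$. The atom thus costs $O(r^2\|g_*\|_1)$, and (a) follows from \eqref{dec}.

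\emph{Part} (b). Let $\mathbf u\in\fH$ be the unit vector of the component $q=1$. For $i\le j$ we have $\varphi_i*g^i\lesssim v\one_{I'}$, where $I'$ is a fixed set of $O(|I_*|)$ points. So this component contributes $O(v|\cR(\one_{I'}\mathbf u)|)$ to the supremum, which has $\ell^1$ norm $O(\|g_*\|_1)$.

The remainder $\sup_{i\le j}|\cR(\varphi_i*\cL^\circ g^i)|$ is at most a sum, over the $O(\log J)$ lengths of $U$, of
\[
\Big(\sum_U\sup_{\max U\le i\le j}|\cR(\varphi_i*\cL^\circ d_U)|^2\Big)^{1/2}.
\]
Write $\varphi_i$ as $\varphi_{\max U}$ plus increments over dyadic intervals, with at most two intervals of each length. This leaves $O(\log^2J)$ square functions in all. By \eqref{phi}, Plancherel's theorem, \eqref{CS} and \eqref{en2}, each has $\ell^1$ norm $O(z^{-\eps_1/20}\|g_*\|_1)$. Now (b) follows from \eqref{dec}. \qed

\section{Proof of Theorem~\ref{T3}}
\subsection{Small scales}
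\begin{proposition}\label{P:finite}
For $J\ge2$,
\[
\|V^2(M_tf:t\le2^J)\|_p\lesssim p_*^6(\log J)^5\|f\|_p.
\]
\end{proposition}
\begin{proof}
Let $T$ be a signed sum of $n\lesssim J^{3p_*}$ increments as in Lemma~\ref{L:RM}. Given finite sets $E,F$, put
\[
r=\big\lceil C\big(p_*\log J+|\log(|E|/|F|)|\big)\big\rceil.
\]
We shall prove that
\begin{equation}\label{r4}
\|T\one_F\|_{\ell^1(E)}\lesssim r^4|F|.
\end{equation}
Since $\sum_{E'}T\one_F=\sum_{-F}T\one_{-E'}$ for every $E'\subset E$, the same bound then holds with $|E|$ in place of $|F|$. Lemmas~\ref{L:sets}(a) and~\ref{L:RM} complete the proof.

Split the increments at powers of two, so that $T=\sum_jD_j$ with $D_j$ made of increments in $[2^j,2^{j+1}]$. Each $D_j$ has norm $O(1)$ on $\ell^1$. So we need only treat $j>r^4$.

In Section~\ref{S:par} take $\ell=r$ and $z=r^{1+\eps_1}$. For every prime $p$ let $m_p$ be its least power exceeding $Q$. Let $m_0$ be the product of the $m_p$ with $p\le z$ or $p\mid q_\chi$. For each $\cI$, the measure with transform $G_\cI$ induces functions $w_0$ and $w_p$. These satisfy our hypotheses by Lemma~\ref{L:gauss}. Let $\cT_\cI$ be the corresponding model operator. Note that $j_0+3r\le r^4$.

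Let $\sigma^\cI_j$ be the measure on $\R^D$ whose transform is the signed sum of increments of $\Theta^\cI$ corresponding to $D_j$. For $i=j-3r$, push $\sigma_j^\cI$ to $\Z^D$ by rounding and convolve it with $\varphi_i$. Call the result $\kappa_i^\cI$. Then
\[
\Big\|D_j-\sum_\cI\cT_\cI[\kappa^\cI_i*\varphi_i]\Big\|_{2\to2}\lesssim nJ^CQ^{-\delta}.
\]
Indeed, at frequencies that are major at scale $2^j$ this follows from Lemma~\ref{L:circle} and \eqref{symbol}, because there $|2^i\circ\theta|\le Q^{-1}$. At other frequencies both multipliers are small, by Lemmas~\ref{L:gauss} and~\ref{L:circle} and \eqref{vdc}. By the choice of $r$, these errors sum to $O(|F|)$ in $\ell^1(E)$.

Finally,
\[
\sum_i|\hat\kappa^\cI_i(\theta)|\lesssim\sum_j|\sigma_j^\cI(\R^D)|+\sum_i\min\{1,|2^{i+3r}\circ\theta|,|2^i\circ\theta|^{-1}\}.
\]
The second sum is $O(r)$. The first vanishes if $\cI=\emptyset$, which by (Z) is the only case for $H_t$. For $A_t$ it is $O(1)$, because $\Theta^\cI_t(0)=t^{|\cI|(\beta-1)}\Theta^\cI_1(0)$ is bounded and monotone. Proposition~\ref{P}(a) now gives \eqref{r4}.
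\end{proof}

\subsection{The continuous operators}
The next lemma follows \cite{DR,JSW}, with attention to constants.

\begin{lemma}\label{L:cont}
For admissible $\cN$ and $1\le u<u'\le\infty$,
\[
\|\cN(\Theta|_u^{u'}f)\|_{L^p(\R^D)}\lesssim p_*^3\|f\|_{L^p(\R^D)}.
\]
Moreover, for $j\ge0$,
\begin{equation}\label{short}
\|V^2(\Theta|_{2^j}^{2^{j+1}}f)\|_2\lesssim\big\|\min\{|2^j\circ\theta|,|2^j\circ\theta|^{-1}\}^\delta\hat f\big\|_2.
\end{equation}
\end{lemma}
\begin{proof}
An increment over a subinterval of $[2^j,2^{j+1}]$ of relative length $2^{-h}$ is $O(\min\{2^{-h},b\})$, where $b=\min\{|2^j\circ\theta|,|2^j\circ\theta|^{-\delta}\}$. Since $\sum_h2^{h/2}\min\{2^{-h},b\}\lesssim b^{1/2}$, the Rademacher--Menshov inequality gives \eqref{short}.

For the first assertion we may take $u=1$ and $u'=\infty$. Let $\psi_i$ be a Littlewood--Paley resolution with $\hat\psi_i$ supported where $|2^i\circ\theta|\asymp1$. Modulo constant paths our operator is $\sum_{l\in\Z}U_l$, where
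\[
U_lf=\sum_{j\ge0}\big(\Theta|_{2^j}^{2^{j+1}}-\Theta_{2^j}\big)(\psi_{j-l}*f).
\]
Each bracket is a path-valued measure of mean zero and bounded $\cN$-variation, supported at scale $2^j$. So the kernel of $U_l$ satisfies H\"ormander's condition with constant $O(1+|l|)$. We claim that
\[
\|\cN(U_lf)\|_2\lesssim2^{-\delta|l|}\|f\|_2.
\]
Vector-valued Calder\'on--Zygmund theory \cite[Chapter I]{St} and interpolation then bound $U_l$ on $L^p$ by $Cp_*(1+|l|)2^{-\delta|l|/p_*}$. These bounds sum to $O(p_*^3)$.

To prove the claim, put $F_j=(\Theta_{2^{j+1}}-\Theta_{2^j})(\psi_{j-l}*f)$ and $F=\sum_jF_j$. Then $\|F\|_2^2\lesssim\sum_j\|F_j\|_2^2\lesssim2^{-2\delta|l|}\|f\|_2^2$. By \eqref{short} we may replace $U_lf$ by the path $-\sum_{j\ge n}F_j$, where $n=\lfloor\log_2^+t\rfloor$. Let $\hat\Gamma_n(\theta)=\exp(-|2^{n-l}\circ\theta|_2^2)$. By Plancherel's theorem,
\[
\sum_n\Big\|\sum_{j\ge n}F_j-\Gamma_n*\Gamma_n*F\Big\|_2^2\lesssim\sum_j\|F_j\|_2^2.
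\]
Following Rota, let $(Z_n)$ have independent increments and laws $\Gamma_n$. With $x$ distributed by Lebesgue measure, $(\Gamma_n*F)(x+Z_n)$ is a reverse martingale. Its mean for fixed $x$ is $\Gamma_n*\Gamma_n*F(x)$. Only finitely many $n$ matter, and conditioning on $x+Z_n$ for the last of them gives a probability space. Admissibility and Jensen's inequality yield $\|\cN(\Gamma_n*\Gamma_n*F)\|_2\lesssim\|F\|_2$.
\end{proof}

\subsection{Large scales}\label{S:large}
For $s\ge s_0$, where $s_0$ is a large constant, let
\[
J_s=2^{2^s},\qquad\tau_s=2^{J_s},\qquad q_s=\operatorname{lcm}(1,\dots,J_s^{1/2})\le3^{\sqrt{J_s}}.
\]
Let $\eta$ be smooth, equal to $1$ for $|\theta|\le1$ and to $0$ for $|\theta|\ge2$. Put $\eta_s(\theta)=\eta(2^{J_s/2}\theta)$ and
\[
L^s_t(\xi)=\sum_{\alpha\in q_s^{-1}\Z^D}G(\alpha)\,(\Theta_t\eta_s)(\xi-\alpha).
\]
The coefficients $G(\alpha)$ are those of a probability measure modulo $q_s$. Hence the multiplier $\sum_\alpha G(\alpha)\eta_s((\xi-\alpha)/2)$ has norm $O(1)$ on every $\ell^p$. After factoring it out, the sampling principle transfers bounds from $\Theta$ to $L^s$. In particular,
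\begin{equation}\label{Ls}
\|\cN(L^s|_u^{u'}f)\|_p\lesssim p_*^3\|f\|_p.
\end{equation}
Modulo constant paths,
\begin{equation}\label{tel}
M|_{\tau_s}^\infty=L^s|_{\tau_s}^\infty+\sum_{s'\ge s}X_{s'},\qquad\text{where}\quad X_s=(M-L^s)|_{\tau_s}^{\tau_{s+1}}+(L^{s+1}-L^s)|_{\tau_{s+1}}^\infty.
\end{equation}

\begin{lemma}\label{L:X}
For admissible $\cN$ we have $\|\cN(X_sf)\|_2\lesssim J_s^{-\delta}\|f\|_2$.
\end{lemma}
\begin{proof}
For the first term we use Lemma~\ref{L:RM} with $p=2$ and $J=J_s^2$. Consider a signed sum of $n\lesssim J_s^{12}$ increments, split at powers of two. Apply Lemma~\ref{L:circle} with $Q=J_s^C$. By Siegel's theorem $1-\beta\gtrsim J_s^{-1/2}$, so the terms with $\cI\ne\emptyset$ are negligible.

The multiplier of the signed sum for $M-L^s$ is therefore $O(J_s^{-1})$, unless $\xi=\alpha+\theta$ with $\den\alpha\le q_s$ and $|\theta|\le2^{1-J_s/2}$. In that case, by Lemma~\ref{L:gauss} and \eqref{vdc}, it equals
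\[
\one_{\den\alpha\,\nmid\, q_s}\,G(\alpha)\sum\pm\Delta\Theta(\theta)+O(J_s^{-1}).
\]
If $\den\alpha\nmid q_s$ then $\den\alpha>J_s^{1/2}$, so $|G(\alpha)|\lesssim J_s^{-\delta}$. Also
\[
\Big|\sum\pm\Delta\Theta(\theta)\Big|\lesssim\sum_j\min\{1,|2^j\circ\theta|,n|2^j\circ\theta|^{-\delta}\}\lesssim\log J_s.
\]
This settles the first term.

In $L^{s+1}-L^s$, the fractions with $\den\alpha\nmid q_s$ have $|G(\alpha)|\lesssim J_s^{-\delta}$, and we use Lemma~\ref{L:cont} and sampling. The other fractions carry the factor $\eta_{s+1}-\eta_s$, which vanishes for $|\theta|\le2^{-J_{s+1}/2}$. For these we sum \eqref{short} over $j\ge J_{s+1}$ and use sampling again.
\end{proof}

By Proposition~\ref{P:finite} and \eqref{Ls}, $\|\cN(X_sf)\|_p\lesssim p_*^62^{5s}\|f\|_p$ for every $p$. Use this at the exponent on the same side of $2$ for which $p_*$ is doubled, and interpolate with Lemma~\ref{L:X}. We obtain
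\[
\sum_{s\ge s_0}\|\cN(X_sf)\|_p\lesssim p_*^6\sum_s2^{5s}\exp(-\delta2^s/p_*)\,\|f\|_p\lesssim p_*^{11}\|f\|_p.
\]
The times $t\le\tau_{s_0}$ contribute $O(\|f\|_p)$. Together with \eqref{Ls} and \eqref{tel}, this proves Theorem~\ref{T3}, and hence Theorem~\ref{T1}. \qed

\section{Proof of Theorem~\ref{T2}}
Here $\cQ=P$, and we write $d=\deg P$. Splitting into dyadic blocks shows that $\sup_N|\mathcal B_Nf|\lesssim\sup_tA_t|f|$. Since $A_t\one_F\le1$, Lemma~\ref{L:sets}(b) reduces the upper bound to
\begin{equation}\label{r1}
\big\|\sup_tA_t\one_F\big\|_{\ell^1(E)}\lesssim r|F|\qquad\text{for }|E|\ge|F|,\quad r=\lceil C\log(2|E|/|F|)\rceil.
\end{equation}

\subsection{Large and small scales}
Let $s\ge s_0$ be minimal with $J_s^\delta\ge|E|/|F|$, where $\delta$ is from Lemma~\ref{L:X}. A change of variables on dyadic intervals bounds $\sup_{t\ge1}|\Theta_tf|$ by a multiple of the Hardy--Littlewood maximal function plus the convolution of $|f|$ with a fixed finite measure. By sampling, $\sup_{t\geq1}|L_t^sf|$ is bounded on $\ell^p$ with constant $O(p/(p-1))$.

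Take $p/(p-1)=r$ and apply H\"older's inequality on $E$. With \eqref{tel} and Lemma~\ref{L:X}, this proves \eqref{r1} for the times $t\ge\tau_s$.

For $t\le\tau_s$ we may assume, by symmetry, that $n>0$ and that $P$ has positive leading coefficient. Let $P$ and $P'$ be positive on $[n_0,\infty)$. For large $j$ define $N_j\asymp2^j$ by $P(N_j)=2^{jd}$. It suffices to bound the supremum, over $j\le J=J_s+O(1)$, of
\begin{equation}\label{block}
2^{-j}\sum_{N_{j-1}\le n<N_j}\Lambda(n)\one_F(x-P(n)).
\end{equation}
If the constant in $r$ is large, then $J$ and $|E|/|F|$ are at most a small power of $Q=e^r$. Each function \eqref{block} has $\ell^1$ norm $O(|F|)$. So we may assume that $j\ge C_3r$, with $C_3$ as large as we need.

\subsection{A sieve majorant}
Lemma~\ref{L:circle} does not apply when $j\asymp r$. We therefore replace the primes by a smooth Selberg weight, as in \cite[Appendix D]{GT1}. If $\mathbb A=\mathbb N$ let $\nu_j=1$. If $\mathbb A=\mathbb P$ let
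\[
\nu_j(n)=\log R\,\Big(\sum_{m\mid n}\boldsymbol\mu(m)\,\varrho\Big(\frac{\log m}{\log R}\Big)\Big)^2,\qquad R=2^{c_0j}\ge Q.
\]
Here $\boldsymbol\mu$ is the M\"obius function, $c_0$ is small, and $\varrho$ is real and smooth, supported in $[-1,1]$, with $\varrho(0)=1$. Since $\nu_j(p)=\log R$ for $p>R$, the function \eqref{block} is $O(K_j*\one_F)$, where
\[
K_j=2^{-jd}\sum_{n_0\le n<N_j}P'(n)\nu_j(n)\one_{\{P(n)\}}.
\]
Put $G_j(\alpha)=\int_{\hat\Z}\nu_j(n)\ex(\alpha P(n))\,dn$. We can write $\nu_j(n)=\sum_{m\le R^2}a_m\one_{m\mid n}$ with $\sum|a_m|\lesssim R^3$.

If $\den\alpha\le2^{j/4}$ and $|2^{jd}\theta|\le2^{j/4}$, comparing sums over progressions with integrals gives
\begin{equation}\label{maj}
\hat K_j(\alpha+\theta)=G_j(\alpha)\hat\varphi_j(\theta)+O(Q^{-1}).
\end{equation}
At all other frequencies $\hat K_j(\xi)=O(Q^{-1})$. Indeed, suppose that $|\hat K_j(\xi)|>R^{-1}$. By partial summation, for some $m\le R^2$ the sum of $\ex(\xi P(mn))$ over some interval has size $\gtrsim2^jR^{-4}$. By (W), $\|q\xi\|\le R^C2^{-jd}$ for some $q\le R^C$. For small $c_0$, such $\xi$ is covered by \eqref{maj}.

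Let $w_p$ be the density modulo $p^\sigma$ of $P(n)$, where $n$ is uniform on $\Z_p$ if $\mathbb A=\mathbb N$, and on $\Z_p^\times$ if $\mathbb A=\mathbb P$.

\begin{lemma}\label{L:exp}
For $j\ge C_3r$ there is an expansion $G_j=\sum_\iota c_{j,\iota}\fG_\iota$ with the following properties. Each $\fG_\iota$ is the transform of a product measure of norm at most $1$, independent of $j$. There is an integer $k_\iota$ such that the factor at $p\nmid k_\iota$ is $w_p$, the other factors form a function modulo $k_\iota^\sigma$, and $\fG_\iota(\alpha)=0$ unless $k_\iota\mid\den\alpha$. Finally,
\[
\sum_{k_\iota\le Q}\sup_j|c_{j,\iota}|\lesssim1,\qquad\sum_\iota|c_{j,\iota}\fG_\iota(\alpha)|\lesssim(\den\alpha)^{-\delta}.
\]
\end{lemma}
\begin{proof}
Let $\mathbb A=\mathbb P$. Write $e^t\varrho(t)=\int\tilde\varrho(u)e^{-itu}du$, where $\tilde\varrho$ decays rapidly. Put
\[
c_p=(1-p^{-(1+iu)/\log R})(1-p^{-(1+iu')/\log R}),\qquad H=2+|u|+|u'|.
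\]
Let $\mu_p$ and $\mu_p'$ be the images under $P$ of Haar measure on $\Z_p$, restricted to $\Z_p^\times$ and to $p\Z_p$ respectively. Expanding the square gives the absolutely convergent formula
\[
G_j(\alpha)=\log R\iint\tilde\varrho(u)\tilde\varrho(u')\prod_p(\mu_p+c_p\mu_p')^\wedge(\alpha_p)\,du\,du',
\]
where $\alpha_p$ is the $p$-part of $\alpha$.

Let $\Pi_l$ be averaging over cosets of $p^{\sigma l}\Z_p$. If $p^e\,\|\,P'(n)$, then by Hensel's lemma $P$ maps $n+p^{e+1}\Z_p$ uniformly onto $P(n)+p^{2e+1}\Z_p$. The set where $p^e\mid P'(n)$ has measure $O(p^{-e/d})$. As $\sigma=4d$, both $(1-\Pi_l)\mu_p$ and $(1-\Pi_l)\mu_p'$ have norm $O(p^{-2l})$. With $b_p=1-1/p+c_p/p$,
\[
\mu_p+c_p\mu'_p=b_pw_p+c_p\Big(\Pi_1\mu_p'-\frac{w_p}p\Big)+\sum_{l\ge2}(\Pi_l-\Pi_{l-1})\mu_p+\sum_{l\ge2}c_p(\Pi_l-\Pi_{l-1})\mu_p'.
\]
Call the terms after the first \emph{corrections}. The second term has level $1$ and norm at most $2|c_p|/p$. The others have level $l\ge2$ and norm $O(p^{2-2l})$. The transform of a correction of level $l$ vanishes unless $\den\alpha_p\in(p^{\sigma(l-1)},p^{\sigma l}]$.

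Multiply out. An index $\iota$ is a choice of one correction at each of finitely many primes, and $k_\iota=\prod p^{l_p}$ records their levels. We normalize the corrections and put all scalars into $c_{j,\iota}$. The structural assertions follow.

We have $|c_p|\le\min\{4,2H\log p/\log R\}$ and $|b_p-1|\le3p^{-1-1/\log R}$. Since $R\ge Q$, Mertens's estimates give
\[
\log R\prod_{p\nmid k_\iota}|b_p|\lesssim H^42^{\omega(k_\iota)},\qquad\sum_{p\le Q}\sup_j\frac{|c_p|}p\le4\log H+O(1).
\]
The first sum in the lemma is therefore $O(\iint|\tilde\varrho(u)\tilde\varrho(u')|H^C)=O(1)$. For the second, at each $p^e\,\|\,\den\alpha$ at most two local terms survive, and each is $O(p^{-e/(2\sigma)})$ by Lemma~\ref{L:gauss} and the bounds above.

If $\mathbb A=\mathbb N$, let $\mu_p$ be the image of all of Haar measure. The same proof applies with $c_p=0$ and $b_p=1$, without the integrals and the factor $\log R$.
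\end{proof}

\subsection{Conclusion}
We use Section~\ref{S:par} twice, with $\ell=\sigma$ and $m_p=p^\sigma$.
\begin{itemize}
\item For $C_3r\le j\le r^{1+40/\eps_1}$ take $z=r$, and use $r^{1+40/\eps_1}$ in place of $J$. This is case (II).
\item For $r^{1+40/\eps_1}<j\le J$ take $z=r^{40/\eps_1}$. This is case (I).
\end{itemize}
In both ranges $j\ge j_0+3r$ and $z^{-\eps_1/20}\log^2J\lesssim1$.

For $k_\iota\le Q$ let $\cT_\iota$ be the model operator associated with $\fG_\iota$ and
\[
m_0=k_\iota^\sigma\prod_{p\le z,\ p\nmid k_\iota}p^\sigma.
\]
Hypothesis \eqref{decay} holds by Lemma~\ref{L:gauss}, since $k_\iota^\sigma\le Q^\sigma$. We claim that
\[
\Big\|K_j*f-\sum_{k_\iota\le Q}c_{j,\iota}\cT_\iota[\varphi_j]f\Big\|_2\lesssim Q^{-\delta}\|f\|_2.
\]
At frequencies that are major at scale $2^j$, the two multipliers agree up to $O(Q^{-1})$, by \eqref{maj}, \eqref{symbol} and Lemma~\ref{L:exp}. Elsewhere both are $O(Q^{-\delta})$, by the same formulas, the estimate following \eqref{maj}, the last bound of Lemma~\ref{L:exp} and the decay of $\hat\varphi_j$.

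Summed over $j$, these errors contribute $O(|F|)$ to \eqref{r1}. By Proposition~\ref{P}(b), the main terms contribute at most
\[
\sum_{k_\iota\le Q}\sup_j|c_{j,\iota}|\,\big\|\sup_j|\cT_\iota[\varphi_j]\one_F|\big\|_{\ell^1(E)}\lesssim r|F|.
\]
This proves \eqref{r1}.

For the lower bound take $f=\one_{\{0\}}$ on $\Z$. If $n\ge2$ is the $m$-th element of $\mathbb A$, then $\mathcal B_nf(P(n))\ge1/m$. The values $P(n)$ are distinct for large $n$. So for $p\le2$ the norm of the maximal operator is at least $(\sum_{m\ge C}m^{-p})^{1/p}\gtrsim(p-1)^{-1}$. \qed

\section{Remarks}\label{S:rem}
The last example, placed on $\Z/M\Z$ with normalized measure, gives sets $F$ of arbitrarily small measure with
\[
\int\sup_N\mathcal B_N\one_F\,d\mu\gtrsim\mu(F)\log(1/\mu(F)).
\]
So no larger Orlicz space can replace $L\log L$ in the $L^1$ bound for the maximal function. We do not know whether almost everywhere convergence alone persists in some class between $L\log L$ and $L^1$. Nor do we know whether $L\log L$ suffices for several commuting transformations.

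The use of (Z) for $\mathcal H_t$ reflects a real obstruction. Let $k=k''=1$, $\mathcal P(n)=n$ and $K(y)=1/y$. Let $\chi$ be an odd real primitive character modulo $q$ with a real zero $\beta\in(0,1)$. On $\Z/q\Z$ with counting measure,
\[
\Big|\sum_x\chi(x)\lim_{t\to\infty}\mathcal H_t\one_{\{0\}}(x)\Big|=2\Big|\sum_p\frac{\chi(p)\log p}p\Big|\ge\frac2{1-\beta}-O(\log q),
\]
by the partial fraction expansion of $L'/L(1,\chi)$. Hence the conclusion of Theorem~\ref{T1}, at the exponent $1+1/\log q$, implies $1-\beta\gtrsim(\log q)^{-11}$.

\end{document}
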